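\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,hmargin={3cm,3cm},centering]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{claim*}{Claim}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{Pointwise multiple averages for distinct real powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For commuting measure preserving transformations $T_1,\ldots,T_d$ and arbitrary distinct positive real numbers $c_1,\ldots,c_d$, we prove that the multiple ergodic averages of bounded functions with iterates $[n^{c_1}],\ldots,[n^{c_d}]$ converge almost everywhere. If no exponent is an integer, the limit is the product of the conditional expectations. Convergence was known when all the exponents are at most $1$, and when all of them are integers. The result answers questions of Frantzikinakis and of Frantzikinakis, Lesigne and Wierdl. Its main ingredient is a multilinear smoothing inequality for real exponents. We also show that commutativity is not needed when one exponent is a non-integer and the others are smaller than $1$.
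\end{abstract}

\maketitle

\section{Introduction and main results}\label{se:1}

Let $T_1,\ldots,T_d$ be invertible measure preserving transformations of a probability space $(X,\mathcal B,\mu)$ and let $f_1,\ldots,f_d\in L^\infty(\mu)$. This article concerns the \emph{multiple ergodic averages}
\begin{equation}\label{E:central}
\frac1N\sum_{n=1}^{N}T_1^{[a_1(n)]}f_1\cdot\ldots\cdot T_d^{[a_d(n)]}f_d,
\end{equation}
where $[\cdot]$ is the integer part. Such averages go back to Furstenberg's proof of Szemer\'edi's theorem \cite{Fu}, and a great deal is known about them in $L^2(\mu)$. They converge in norm for commuting transformations and integer polynomials $a_i$ (see \cite{HK,W}). For $a_i(n)=n^{c_i}$ with distinct positive non-integer exponents, Frantzikinakis showed that the norm limit is $\prod_i\E(f_i|\cI(T_i))$, first for one transformation \cite{F1} and then for commuting ones \cite{F2}. Here $\cI(T)$ is the $\sigma$-algebra of $T$-invariant sets.

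Much less is known almost everywhere. For $d=1$, convergence along polynomials is due to Bourgain \cite{Bo2}, and convergence along $[n^c]$ can be found in \cite{BW,BKQW}. For general $d$ and distinct powers $a_i(n)=n^{c_i}$, two ranges of exponents have been settled. Donoso, Koutsogiannis and Sun \cite{DKS} treated a large class of sublinear functions, and obtained the range $c_i\le1$ with no commutativity assumption. Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}, following the bilinear theorem of Krause, Mirek and Tao \cite{KMT}, treated commuting transformations and integer polynomials of distinct degrees, which gives the range $c_i\in\N$.

The results that we know of for non-integer exponents larger than $1$ are of a different kind. Those of \cite{Da,FoK,M} concern polynomials in a single sequence $[n^c]$ with $c$ close to $1$, and Bergelson, Mondal and Son \cite{BMS} handle distinct exponents for irrational rotations. Frantzikinakis \cite{F3} asked for the pointwise convergence of the averages of $T^{[n^a]}f\cdot T^{[n^b]}g$ for distinct positive non-integers $a,b$. The case of $T^nf\cdot S^{[n^c]}g$ with commuting $T,S$ and $c>1$ was raised by Frantzikinakis, Lesigne and Wierdl \cite{FLW}.

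\medskip

We prove convergence in the whole range of distinct exponents.

\begin{theorem}\label{T:main}
Let $c_1,\ldots,c_d$ be distinct positive real numbers, let $T_1,\ldots,T_d$ commute, and let $f_1,\ldots,f_d\in L^\infty(\mu)$. Then the averages
\begin{equation}\label{E:powers}
\frac1N\sum_{n=1}^{N}T_1^{[n^{c_1}]}f_1(x)\cdot\ldots\cdot T_d^{[n^{c_d}]}f_d(x)
\end{equation}
converge for $\mu$-a.e. $x\in X$. The limit is
\[
\prod_{i:\,c_i\notin\N}\E(f_i|\cI(T_i))(x)\cdot\lim_{N\to\infty}\frac1N\sum_{n=1}^N\ \prod_{i:\,c_i\in\N}T_i^{n^{c_i}}f_i(x).
\]
\end{theorem}

\begin{remark*}
The last limit exists by \cite{KMPWW}, and this is our only use of that paper. When no $c_i$ is an integer, that limit is $1$, and the only pointwise ergodic theorem that we need is the one for $d=1$.
\end{remark*}

\subsection{Smoothing implies pointwise convergence}
Theorem~\ref{T:main} follows by approximation from a rate for coboundaries.

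\begin{theorem}\label{T:rate}
In the setting of Theorem~\ref{T:main}, suppose that $c_j\notin\N$ and $f_j=T_jg-g$ for some $j$, and that $g,f_1,\ldots,f_d$ are bounded by $1$. Then the $L^1(\mu)$ norm of \eqref{E:powers} is at most $C\exp(-(\log N)^c)$, where $C,c>0$ depend only on the exponents.
\end{theorem}

The rate comes from an inequality on the torus. Put $I=[1/4,1/2]$ and $Z=\T^d\times I$, with normalized Lebesgue measure. For $z=(x,t)\in Z$ let $\pi_iz=x+t^{c_i}e_i$, and set
\[
\Lambda(W;F_1,\ldots,F_d)=\int_ZW(z)\prod_{i=1}^dF_i(\pi_iz)\,dz.
\]

\begin{theorem}\label{T:smooth}
Let $c_1,\ldots,c_d$ be distinct positive real numbers, $0<r\le1$ and $M\ge2$. Let $W,F_1,\ldots,F_d$ be measurable and bounded by $1$, and let $W$ be $r^{-1}$-Lipschitz in $t$. If, for some $j$, we have $\widehat F_j(\xi)=0$ whenever $|\xi_j|<M/r$, then
\[
|\Lambda(W;F_1,\ldots,F_d)|\le C\exp(-(\log M)^c),
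\]
where $C,c>0$ depend only on the exponents.
\end{theorem}

Inequalities of this type with $r=1$ are known, with a power saving, for $d=2$ \cite{CDR,HL} and for integer exponents \cite{KMPWW}. Like Christ, Durcik and Roos \cite{CDR}, we reduce the problem to a sublevel set estimate for a linear equation satisfied by local frequencies. To prove that estimate we differentiate approximate solutions of the equation, which are only measurable and only satisfy it on a sparse set. Smoothing for fewer functions makes them continuous. Their increments are again solutions, as in the difference quotient method of elliptic regularity, and this makes them locally additive. Additive combinatorics, used in the manner of Gowers \cite{G}, then makes them affine at a suitable scale.

The passage from integrals to sums is an induction on scales with a bounded number of steps. Each step uses known tools. These are Taylor expansion on short intervals as in \cite{F1}, Bergelson's PET induction \cite{Be} with the coefficient tracking of \cite{DFKS}, concatenation \cite{TZ,KKL}, and the degree lowering of Peluse and Prendiville \cite{PP}. The twists that we carry through the induction play the role of the non-ergodic eigenfunctions of \cite{FK}.

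\subsection{Pointwise averages without commutativity}
A much simpler argument adds one superlinear iterate to the main theorem of \cite{DKS}.

\begin{theorem}\label{T:weights}
Let $c>1$ be a non-integer, $(X,\mu,T)$ a system and $f\in L^\infty(\mu)$. For $\mu$-a.e. $x$ the following holds. If $w$ is a bounded sequence with $\sum_{n\le N}|w(n+1)-w(n)|\ll N/(\log N)^{1+\varepsilon}$ for some $\varepsilon>0$, then
\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^Nw(n)\big(T^{[n^c]}f(x)-\E(f|\cI(T))(x)\big)=0.
\]
\end{theorem}

In particular, a factor $T_0^{[n^c]}f_0$ on a further system can be inserted in \cite[Theorem~1.1]{DKS}, for any coupling, provided that the sublinear functions there are $O(x/(\log x)^{1+\varepsilon})$.

\begin{corollary}\label{C:noncomm}
Let $c_1>\ldots>c_d>0$ with $c_1\notin\N$ and $c_2<1$. Then, with no commutativity assumption, the averages \eqref{E:powers} converge a.e. to $\prod_i\E(f_i|\cI(T_i))$.
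\end{corollary}

\begin{remark*}
The condition $c_2<1$ is necessary: along two injective sequences, the averages may diverge for non-commuting transformations \cite[\S1.2.4]{FLW}. It is natural to expect that Theorem~\ref{T:main} only needs the $T_i$ with $c_i\ge1$ to commute. We do not prove this.
\end{remark*}

\subsection*{Definitions and notations}
We write $Tf=f\circ T$ and $e(u)=e^{2\pi iu}$. The symbol $\E$ denotes an average, $\|u\|$ is the distance from $u$ to $\Z$, and $\R^m$ carries the maximum norm. We put $\gamma_i(t)=t^{c_i}$, $\Delta_vF=F(\cdot+v)\overline F$ and $\partial_vF=F(\cdot+v)-F$. A \emph{scale} is a number $\rho=2^{-n}\le1$. A \emph{$\rho$-cube} is a dyadic cube of side $\rho$ in $\T^d=[0,1)^d$. A \emph{$(\rho,i)$-segment} is a dyadic interval of length $\rho$ on a line parallel to $e_i$. Note that $\pi_iz$ is uniformly distributed and independent of $t$. All sets and selections below are taken to be measurable. The positive constants $c,C$ and those implied by $O$, $\ll$, $\asymp$ depend only on fixed data.

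\section{Negligible quantities and box norms}\label{se:2}

\subsection{A language for quasi-polynomial bounds}
Fix a non-principal ultrafilter on $\N$. Every object may depend on a hidden index, unless it is called \emph{fixed}, as are $d$ and the $c_i$. Assertions are meant for a set of indices in the ultrafilter, and $L$ is a parameter that tends to infinity with the index.

A number $a$ is \emph{negligible} if $|a|\le\exp(-L^c)$ for some fixed $c>0$, and \emph{substantial} otherwise. It is \emph{moderate} if $|a|\le\exp(L^c)$ for every fixed $c>0$. Thus $a\neq0$ is substantial exactly when $1/a$ is moderate. The number $L$ is moderate, and so is $\exp((\log K)^C)$ for moderate $K\ge2$. We write $a\lesssim b$ if $|a|\le Kb$ with $K$ moderate. Sets are called negligible or substantial according to their normalized measure.

When applied to functions or families, these words always refer to uniform bounds. A statement proved for all sequences of data is automatically uniform, because we may select nearly worst data for each index. Similarly, a bounded family of quantities, each with its own parameter $L$, satisfies a bound $C\exp(-L^c)$ if and only if it is negligible along every sequence with $L\to\infty$. We often pigeonhole among moderately many alternatives, which keeps a substantial set substantial.

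\subsection{Classical estimates}
For fixed distinct reals $b_1,\ldots,b_m$ and $\zeta\ne0$,
\begin{equation}\label{E:remez}
\Big\{t\in I:\Big|\sum_l\zeta_lt^{b_l}\Big|\le\eta|\zeta|\Big\}\ \text{is a union of $O(1)$ intervals of total length $O(\eta^c)$.}
\end{equation}
This follows from Descartes' rule and the non-vanishing of the Wronskian. We also use two exponential sum estimates.

(vdC) Let $N^{c}\le A\le N^C$, and let $s\ge2$ be least with $AN^{-s}\le N^{-1/2}$. If $|\phi^{(s)}|=AN^{-s+O(\eta)}$ on an interval of length at most $N$, with $\eta$ sufficiently small, then the sum of $e(\phi(n))$ over this interval is $O(N^{1-c'})$ with $c'>0$. This is a case of van der Corput's test \cite[Theorem~5.13]{Ti}.

(Weyl) Let $P(n)=\sum\beta_\alpha n^\alpha$ be a real polynomial of fixed degree in a fixed number of variables, each ranging over $\{1,\ldots,H\}$. If $|\E_ne(P(n))|\ge1/K$ with $2\le K\le H^c$, then some positive integer $q\le K^C$ satisfies $\|q\beta_\alpha\|\le K^CH^{-|\alpha|}$ for all $\alpha\ne0$. See for instance \cite{GT}.

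\subsection{Box norms}
Let $\mu_1,\ldots,\mu_s$ be symmetric probability measures on $\R^d$ with $\widehat\mu_j\ge0$. For $F$ on $\T^d$ put
\[
[F]_{\mu_1,\ldots,\mu_s}=\E_{v_j\sim\mu_j}\int\Delta_{v_1}\cdots\Delta_{v_s}F.
\]
Since $[F]_\mu=\sum_\xi|\widehat F(\xi)|^2\widehat\mu(\xi)$, this quantity is non-negative and increasing in each $\widehat\mu_j$. Let $\nu_{\ell,i}$ be the centered Gaussian measure on $\R e_i$ with standard deviation $\ell$. We write $\nu^{\times s}$ for $s$ copies of $\nu$.

For a segment $J$, let $\|F\|_{U^s(J)}$ be the Gowers norm on $\R$ of $F1_J$, after rescaling $J$ to unit length. An \emph{$(\ell,i)$-character} is a function equal to $a\,e(\xi x_i)$ on each $(\ell,i)$-segment, where $|a|\le1$ and the \emph{frequency} $\xi\in\R$ depend on the segment. Finally, $F$ is \emph{$\lambda$-regular} in the direction $e_i$ if $\|\partial_{ve_i}F\|_1\lesssim\lambda|v|$ for all $v$.

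\begin{lemma}\label{L:local}
Let $F$ be moderate, $\ell$ a negligible scale and $s\ge2$ fixed. If $[F]_{\nu_{\ell,i}^{\times s}}$ is substantial, then $\|F\|_{U^s(J)}$ is substantial for a substantial set of $(\ell,i)$-segments $J$. If $s=2$, then $\int F\chi$ is substantial for some $(\ell,i)$-character $\chi$.
\end{lemma}

\begin{proof}
Cut each line into segments $J'$ of length $K\ell$. Keeping only the cubes with all their vertices in one $J'$ costs $\lesssim1/K$, which is acceptable for some moderate $K$. By non-negativity, we can bound the Gaussians by $\ell^{-1}dv_j$ one at a time. The triangle inequality for $U^s$ then passes from $J'$ to its $K$ subsegments. For the last assertion use $\|G\|_{U^2}^4\le\|G\|_2^2\|\widehat G\|_\infty^2$.
\end{proof}

\section{The key smoothing property}\label{se:3}

We prove three statements together by induction on $d$, for all choices of exponents.

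\begin{itemize}
\item[$(\mathrm T_d)$] Theorem~\ref{T:smooth} holds.
\item[$(\mathrm U_d)$] Theorem~\ref{T:smooth} holds when $W$ is $r^{-1}$-Lipschitz in all the variables.
\item[$(\mathrm S_d)$] There are no functions $\Xi_i\colon\T^d\to[-1,1]$ and substantial set $E\subseteq Z$ on which $\sum_ic_it^{c_i}\Xi_i(\pi_iz)$ is negligible and $\max_i|\Xi_i(\pi_iz)|$ is substantial.
\end{itemize}

They are used in the following two forms. First, for weights as in $(\mathrm T_d)$ or $(\mathrm U_d)$ respectively,
\begin{equation}\label{E:replace}
\parbox{0.82\textwidth}{if $\rho/r$ is negligible, then replacing $F_i$ by its averages on $(\rho,i)$-segments, or by $F_i*\nu_{\rho,i}$, changes $\Lambda$ negligibly.}
\end{equation}
Indeed, the smooth projection of the difference to $|\xi_i|\le(\rho r)^{-1/2}$ is $O((\rho/r)^{1/2})$. Second, let $|\Xi_i|\le2$, let $\kappa$ be negligible and $\omega\ge e^{-O(L)}$. Applying $(\mathrm S_d)$ to the $O(L)$ dyadic sizes of the maximum, we see that
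\begin{equation}\label{E:sub}
\Big\{z:\Big|\sum_ic_it^{c_i}\Xi_i(\pi_iz)\Big|\le\kappa\omega,\ \max_i|\Xi_i(\pi_iz)|>\omega\Big\}\ \text{is negligible.}
\end{equation}

The statement $(\mathrm T_1)$ is an integration by parts and $(\mathrm S_1)$ is trivial. \emph{For the rest of this section $d\ge2$, and $(\mathrm T_{d-1})$ and $(\mathrm S_{d-1})$ are assumed.} They apply on $\T^d$ to any $d-1$ of the indices, with the remaining coordinate as a parameter.

\subsection{Approximate solutions}
A \emph{solution} on $E\subseteq Z$ with negligible \emph{error} $\varepsilon$ is a tuple $\Xi$ of functions $\Xi_i\colon\T^d\to[-1,1]^m$, with $m$ fixed, such that
\begin{equation}\label{E:B}
\Big|\sum_{i=1}^dc_it^{c_i}\,\Xi_i(\pi_iz)\Big|\le\varepsilon\qquad(z\in E).
\end{equation}
It is \emph{non-trivial} if $E$ is substantial and $\max_i|\Xi_i(\pi_iz)|$ is substantial on $E$. It is \emph{split} if there are functions $\theta_i\colon\T^d\to\R^m$, of any size, with
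\begin{equation}\label{E:A}
\Big|\Xi_d(\pi_dz)-\theta_0(x)-\sum_{i=1}^{d-1}\theta_i(\pi_iz)\Big|\le\varepsilon\qquad(z=(x,t)\in E).
\end{equation}
We call a solution \emph{admissible} if it is split, or if $(\mathrm U_d)$ holds. The next proposition is used twice, first to prove $(\mathrm U_d)$ and then to prove $(\mathrm S_d)$.

\begin{proposition}\label{P:nosol}
No admissible solution is non-trivial.
\end{proposition}

We say that $\Xi$ has \emph{type $(\rho,\omega,K)$} on $E$ if, for every $i$ and every $\rho$-cube $Q$, the set $\Xi_i(Q\cap\pi_iE)$ is covered by $K$ sets of diameter at most $\omega$. A point $p$ of a cube or segment is \emph{$(\beta,\omega)$-popular} in it, for $\Xi_i$, if $|\Xi_i(p')-\Xi_i(p)|\le\omega$ for a proportion at least $\beta$ of its points $p'$. By taking a maximal separated set, we see that the values at the popular points are covered by $1/\beta$ sets of diameter $4\omega$.

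\begin{lemma}[Continuity]\label{L:cont}
For every negligible scale $\sigma\ge e^{-L}$ there is a negligible $\kappa\ge\sigma$ with the following property. Let $\Xi$ be an admissible solution of type $(\rho,\omega,1/\kappa)$ on $E$, with $e^{-L}\le\rho\le\omega\le8$ and error at most $\sigma\omega$. Let $\delta$ be substantial. Then, after a set of measure at most $\delta$ is removed from $E$, the solution has type $(\sigma\rho,\kappa\omega,K)$ with $K\ll\delta^{-C}$.
\end{lemma}

\begin{proof}
In the split case put $k=d-1$ and $m_i(t)=c_it^{c_i}/(c_dt^{c_d})$. Otherwise put $k=d$, $m_i(t)=c_it^{c_i}$ and all $\theta_i=0$. In both cases $|m_i'|\asymp1$ and
\begin{equation}\label{E:both}
\theta_0(x)+\sum_{i=1}^k\big(m_i(t)\Xi_i+\theta_i\big)(\pi_iz)=O(\sigma\omega)\qquad(z\in E).
\end{equation}
We may use \eqref{E:replace} for the indices $i\le k$, by $(\mathrm T_{d-1})$ in the first case and by $(\mathrm U_d)$ in the second. Let $\eta$ be a negligible bound for its cost when the ratio of the scales is at most $\sigma^{1/2}$. Put $\kappa=\max(\eta,\sigma)^c$ with $c$ small, and $\tau=\kappa^4\omega$. Let $\beta$ be small and substantial.

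\smallskip
\noindent\textbf{Step 1: $\Xi_i$ in the direction $e_i$, for $i\le k$.} Take $i=1$, say. Let $U$ be the set of points that are not $(\beta,\kappa^2\omega)$-popular in their $(\sigma\rho,1)$-segment. Give each $p\in\pi_iE$ one of $\kappa^{-O(1)}$ labels, so that the label and the $\rho$-cube of $p$ determine $\Xi_i(p)$, and $\theta_i(p)$ modulo $\omega\Z^m$, up to $\tau$. For $i=1$ we label only the points of $U$.

For a tuple $a$ of labels, insert the corresponding values in the left side of \eqref{E:both}. Let $W_a(z)$ be a smooth cutoff to the event that the result is $O(\tau)$ modulo $\omega\Z^m$. Multiply it by a smooth cutoff that vanishes when some $\pi_iz$ is on the boundary of a $\rho$-cube, and equals $1$ outside a set of measure $O(\kappa)$. Then $W_a$ is $O(\kappa^{-4}/\rho)$-Lipschitz in $t$, and also in $x$ in the second case. Apply \eqref{E:replace} to the indicators of the label classes and sum over $a$. This gives
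\[
|E\cap\pi_1^{-1}U|\le\int_Z\mathbb P\Big(p_1\in U,\ \theta_0(x)+\sum_{i\le k}(m_i(t)\Xi_i+\theta_i)(p_i)\equiv O(\tau)\Big)dz+O(\kappa),
\]
where the $p_i$ are independent and uniform on the $(\sigma\rho,i)$-segments of the points $\pi_iz$.

By Cauchy--Schwarz, the square of the integral is at most the probability that $p_1\in U$ and that an independent copy $p_1'$ satisfies
\[
m_1(t)\big(\Xi_1(p_1)-\Xi_1(p_1')\big)+\theta_1(p_1)-\theta_1(p_1')\equiv O(\tau)\pmod{\omega\Z^m}.
\]
The pair $(p_1,p_1')$ is independent of $t$. If $|\Xi_1(p_1)-\Xi_1(p_1')|>\kappa^2\omega$, the congruence holds for a set of $t$ of measure $O(\kappa^2)$. The other pairs with $p_1\in U$ have probability at most $\beta$. Hence $|E\cap\pi_1^{-1}U|\ll\beta^{1/2}$, and we remove these sets from $E$.

\smallskip
\noindent\textbf{Step 2: $\Xi_d$ in the direction $e_d$, in the split case.} Fix $x$, and let $t$ range over an interval on which $\pi_dz$ stays in one $(\sigma\rho,d)$-segment. By Step 1 and \eqref{E:B}, the values $\Xi_d(\pi_dz)$ with $z\in E$ are covered by $O(\beta^{1-d})$ sets of diameter $O(\kappa^2\omega)$. So, after removing measure $O(\beta)$ from $E$, each $\pi_dz$ is $(\beta^d,O(\kappa^2\omega))$-popular in its segment.

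\smallskip
\noindent\textbf{Step 3: all directions.} For every $i$, every $t$ and every $(\sigma\rho,i)$-segment $J$, we can now divide $E\cap(J\times\{t\})$ into $K_0\ll\beta^{-d}$ \emph{$i$-classes}. On each class, $\Xi_i(\pi_iz)$ varies by $O(\kappa^2\omega)$ and every $\pi_lz$ stays in one $\sigma\rho$-cube. Suppose that $z$ and $z+ve_i$ are in the same $i$-class. Subtracting the two instances of \eqref{E:B} gives an equation with $d-1$ terms. For each $v$, \eqref{E:sub} then shows that, outside a negligible set of such $z$,
\begin{equation}\label{E:transv}
|\partial_{ve_i}\Xi_l(\pi_lz)|\le\kappa\omega/(4d)\quad\text{for all }l.
\end{equation}

Let $B$ be the set of $z\in E$ for which some $\pi_lz$ is not $(\beta',\kappa\omega/4)$-popular in its $\sigma\rho$-cube. Choose $z_0\in Z$ at random, and obtain $z_i$ from $z_{i-1}$ by resampling the $i$-th coordinate in its dyadic interval of length $\sigma\rho$. Consider the event that all the $z_i$ lie in $B$ and that $z_{i-1},z_i$ share an $i$-class for each $i$. Its probability is at least $\frac12|B|(|B|/2dK_0)^d$. To see this, for $i=d,\ldots,1$ in turn, delete the $i$-classes whose remaining part in $B$ has density less than $|B|/2dK_0$ in their segment. On the other hand, by \eqref{E:transv} and the definition of $B$, the probability is at most $\beta'$ plus a negligible quantity. Taking $\beta=c\delta^2$ and then $\beta'=c\delta^C$ gives $|B|\le\delta/2$. Removing $B$ finishes the proof.
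\end{proof}

The next lemma concerns a single function.

\begin{lemma}[Additive and continuous functions are affine]\label{L:affine}
Let $S\subseteq[0,1)^d$, $\Xi\colon S\to[-1,1]^m$ and $\varepsilon_1>0$. Suppose that the triples $(p,p',v)$ with
\[
p,\ p',\ p+v,\ p'+v\in S\quad\text{and}\quad|\partial_v\Xi(p)-\partial_v\Xi(p')|\le\varepsilon_1
\]
form a substantial set. Let $\rho_0>\ldots>\rho_J$ be scales. Then there are a substantial $S'\subseteq S$ and $R=L^{o(1)}$ such that, for each moderate $K$, all but $R$ indices $j<J$ have the following property.

Suppose that $\varepsilon_1\le\omega\le1$, that $S''\subseteq S'$ has measure at least $1/K$, and that $\Xi(S''\cap Q)$ is covered by $K$ sets of diameter $\omega$ for every $\rho_{j+1}$-cube $Q$. Then there are a linear map $A$ with $|A|\lesssim1/\rho_j$ and a coloring of $S'$ with moderately many colors such that
\[
|\Xi(p)-\Xi(p')-A(p-p')|\lesssim\omega
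\]
whenever $p,p'$ have the same color and lie in the same $\rho_j$-cube.
\end{lemma}

\begin{proof}
Take a scale $\rho_*\le e^{-L}\varepsilon_1\rho_J$. By the Lebesgue density theorem, if $\rho_*$ is small enough we can delete a negligible part of $S$ so that $S$ fills at least half of each $\rho_*$-cube that it meets, and $[\Xi/\varepsilon_1]$ is constant on its part in each such cube. Put $n_*=\rho_*^{-d}$. The graph
\[
G=\{([p/\rho_*],[\Xi(p)/\varepsilon_1]):p\in S\}\subseteq\Z^{d+m}
\]
has at most $n_*$ points and additive energy $\gtrsim n_*^3$. The Balog--Szemer\'edi--Gowers theorem \cite{G,TV} gives $G'\subseteq G$ with $|G'|\gtrsim n_*$ and $|G'+G'|\le K_1|G'|$, where $K_1$ is moderate. By Sanders' theorem \cite[Theorem~1.1]{S}, $2G'-2G'$ contains a proper symmetric progression $P$ of rank $R\ll\log^62K_1$ and size at least $\exp(-O(\log^72K_1))|G'|$. Pl\"unnecke's inequality gives $|G'+P|\lesssim n_*$. Hence $|P|\lesssim n_*$, and some translate of $P$ contains $\gtrsim n_*$ points of $G'$. Let $S'$ be the corresponding part of $S$.

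Thus there are a symmetric box $B\subseteq\R^R$, linear maps $v,y$ on $\R^R$, and a \emph{parameter} $n(p)\in B\cap\Z^R$ for each $p\in S'$, such that
\[
p=p_0+v(n(p))+O(\rho_*),\qquad\Xi(p)=y_0+y(n(p))+O(\varepsilon_1),
\]
and $|2B\cap\Z^R|\le2^R|P|\lesssim n_*$. Let $k_0$ be a sufficiently large moderate integer, depending on $K$, and put
\[
k=Rk_0,\qquad B_j=\{w\in B:|v(w)|\le\rho_j\},\qquad V_j=\operatorname{span}(\Z^R\cap k^{-1}B_j).
\]
The spaces $V_j$ decrease, so $V_j=V_{j+1}$ for all but $R$ indices. Take such a $j$, and let $S''$ and $\omega$ be as in the statement.

We claim that
\begin{equation}\label{E:nolist}
|y(n)|\ll\omega\qquad(n\in\Z^R\cap k_0^{-1}B_{j+1}).
\end{equation}
Let $\mathcal N$ be the set of parameters of $S''$. The sets $\mathcal N+ln$, $0\le l<k_0$, lie in $2B$. Suppose that $|y(n)|>C\omega$. A point common to several of these sets produces as many points of $S''$, within $O(\rho_{j+1})$ of each other, whose values are more than $\omega$ apart. So each point belongs to $O(K)$ of the sets, and $k_0n_*/K\ll K2^R|P|$. This is false for our $k_0$, which proves \eqref{E:nolist}.

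Choose a basis $(n_l)$ of $V_j$ in $\Z^R\cap k^{-1}B_{j+1}$. Any $w\in V_j\cap(2k_0)^{-1}B$ with $v(w)=0$ can be written as $n+\sum\alpha_ln_l$ with $n\in\Z^R$ and $|\alpha_l|\le1/2$. Then $n\in k_0^{-1}B_{j+1}$, so $|y(w)|\ll R\omega$ by \eqref{E:nolist}. Hence $|y(w)|\lesssim\omega\|w\|_B$ on $V_j\cap\ker v$, where $\|\cdot\|_B$ is the norm with unit ball $B$. Extend this restriction of $y$ to $V_j$ by Hahn--Banach, and subtract the extension from $y$. The difference factors through $v$. So there is a linear $A$ with $|y(w)-Av(w)|\lesssim\omega$ on $V_j\cap B$.

Color $p$ by the position of $n(p)$ in a partition of $B$ into $(2k)^R$ congruent boxes, and by the position of $p$ in its $\rho_j$-cube up to $\rho_j/2k$. If $p,p'$ share a color and a cube, then $n(p)-n(p')\in\Z^R\cap k^{-1}B_j\subseteq V_j$. Some color has substantial density in some cube, which forces $|A|\lesssim1/\rho_j$. The errors $O(\rho_*)$ are therefore harmless, and the lemma follows.
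\end{proof}

A \emph{relation} on $E$ is an expression $\sum_ip_i(t)\cdot\Xi_i(\pi_iz)$, with fixed smooth $p_i\colon I\to\R^m$, that is negligible on $E$. We now show that relations can be differentiated.

\begin{lemma}[Differentiation]\label{L:diff}
Let $\Xi$ be a non-trivial admissible solution on $E$, and fix finitely many relations. There are a set $E'\subseteq E$ and a non-trivial admissible solution $\Xi_i'=(\Xi_{i,0},\ldots,\Xi_{i,d})$ on $E'$, with $\R^m$-valued $\Xi_{i,l}$, such that each of the given relations yields the following relations on $E'$:
\begin{equation}\label{E:prolong}
\sum_ip_i\cdot\Xi_{i,l}(\pi_iz)\quad(0\le l\le d),\qquad\sum_i\big(tp_i'\cdot\Xi_{i,0}+c_it^{c_i}p_i\cdot\Xi_{i,i}\big)(\pi_iz).
\end{equation}
\end{lemma}

\begin{proof}
We include the components of \eqref{E:B} among the relations. We shrink $E$ a fixed number of times, always keeping it substantial.

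\smallskip
\noindent\textbf{Step 1: a range of scales.} Let $\rho_0\ge e^{-L/4}$ be a negligible scale such that $\varepsilon=\rho_0^4$ bounds the error and all the relations. Let $\kappa_1\ge\rho_0$ be given by Lemma~\ref{L:cont} for $\sigma=\rho_0$, and fix $c$ with $\kappa_1\le\exp(-L^{3c})$. Now take a scale $\sigma\asymp\exp(-L^c)$, let $\kappa$ be given by Lemma~\ref{L:cont} for this $\sigma$, and put $J=[L^c]$ and $\rho_j=\sigma^j\rho_0$.

For $\rho_j\ge\rho_0^2$, let $\omega_j(z)\in[\rho_j,2]$ be the least power of two such that every $\pi_iz$ is $(\kappa,\omega_j(z))$-popular in its $\rho_j$-cube. There are $O(L^2)$ pairs $(j,\omega)$, and $\Xi$ has type $(\rho_j,4\omega,1/\kappa)$ on $E\cap\{\omega_j=\omega\}$. By Lemma~\ref{L:cont} with $\delta=|E|/L^3$, we may assume that, for a moderate $K$ and all $j,\omega$,
\begin{equation}\label{E:types}
\Xi\ \text{has type}\ (\rho_{j+1},4\kappa\omega,K)\ \text{on}\ E\cap\{\omega_j=\omega\}.
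\end{equation}
Let $j_0$ minimize $\omega_j(z)\rho_j^{-3}$. We may assume that $j_0$ and $\bar\omega=\omega_{j_0}(z)$ are constant on $E$. Comparison with $j=0$ gives $\rho_{j_0}\ge\rho_0^{3/2}/2$. So the indices $j_0\le j\le j_0+J+1$ are in our range, and for them
\begin{equation}\label{E:nodrop}
\kappa\omega_j(z)\ge\sigma^{3J+4}\bar\omega\ge\kappa_1\bar\omega.
\end{equation}
Put $r=\rho_{j_0+1}$. For each $i$ and each $r$-cube $Q$, keep one of the covering sets from \eqref{E:types}, chosen at random. In this way we may assume that $\Xi_i$ varies by at most $\bar\omega$ on $Q\cap\pi_iE$.

\smallskip
\noindent\textbf{Step 2: additivity.} We do the following for $i=1,\ldots,d$ in turn. First delete from $E$ the fibers of $\pi_i$ in which $E$ has density less than $|E|/2$. For $v\in[-r,r]^d$, let $E_v$ be the set of $z\in E$ such that $z+v\in E$ and, for every $l$, the points $\pi_lz$ and $\pi_lz+v$ share an $r$-cube. By Cauchy--Schwarz, $E_v$ is substantial for a substantial proportion of $v$.

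The functions $\partial_v\Xi_l/\bar\omega$, set to $0$ where they exceed $1$, form an admissible solution on $E_v$. It has type $(1,2,1)$ and error at most $2\rho_0^2$. By Lemma~\ref{L:cont}, it has type $(\rho_0,2\kappa_1,K')$ on half of $E_v$, with $K'$ moderate. Since $r\le\rho_0$, another use of Cauchy--Schwarz shows that $\Xi_i$ on $Q\cap\pi_iE$, rescaled, satisfies the hypothesis of Lemma~\ref{L:affine} with $\varepsilon_1=2\kappa_1\bar\omega$, for a substantial proportion of the $r$-cubes $Q$. Apply that lemma with the scales $\rho_j/r$, $j_0<j\le j_0+J+1$. Keep only those $z$ for which $\pi_iz$ lies in one of the resulting sets $S'$. Because of the first deletion, $E$ remains substantial.

\smallskip
\noindent\textbf{Step 3: a good scale.} Use the constant $\max(K,L^4/|E|)$ in Lemma~\ref{L:affine}. As $dR<J$, each $z\in E$ has an index $j\in(j_0,j_0+J]$ that is good for the $r$-cubes of all the points $\pi_iz$. Make $j$ and $\omega=\omega_j(z)$ constant, which costs a factor $O(L^2)$. Then discard the cubes in which $\pi_iE$ is too sparse to serve as $S''$. By \eqref{E:types} and \eqref{E:nodrop}, the lemma applies in the remaining cubes with diameter $4\kappa\omega$. Put $\rho=\rho_j$ and keep one random color in each cube. We obtain linear maps $A_i(p)$, constant on $r$-cubes, with $|A_i|\lesssim1/\rho$ and
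\begin{equation}\label{E:taylor}
|\Xi_i(p')-\Xi_i(p)-A_i(p)(p'-p)|\lesssim\kappa\omega
\end{equation}
for all $p,p'\in\pi_iE$ in the same $\rho$-cube.

\smallskip
\noindent\textbf{Step 4: the new solution.} Cut $Z$ into cubes of side $\rho$, and each of them into $O(1)$ cells on which every $\pi_iz$ stays in one $\rho$-cube. Let $N(z)$ be the set of $(v,s)$ such that $z+(v,s)$ lies in $E$ and in the cell of $z$. Let $N_0(z)=\{v:(v,0)\in N(z)\}$. There is a substantial $E'\subseteq E$ on which $|N(z)|\gtrsim\rho^{d+1}$, $|N_0(z)|\gtrsim\rho^d$, and $\max(1,\max_{i,l}|A_i(\pi_iz)e_l|)\in[a/2,a]$ for a single number $a$.

We have $\omega\ll a\rho$. Otherwise $\omega/2\ge\rho$, and \eqref{E:taylor} on $N_0(z)$ would make every $\pi_iz$ a $(\kappa,\omega/2)$-popular point, against the definition of $\omega_j(z)$. So the error in \eqref{E:taylor} is $\lesssim\kappa a\rho$.

On $\pi_iE'$ put $\Xi_{i,0}=\Xi_i/a$ and $\Xi_{i,l}=A_ie_l/a$, and let these functions vanish elsewhere. Their maximum is substantial on $E'$: this follows from the choice of $a$ if $a>2$, and from the non-triviality of $\Xi$ otherwise. Subtract a relation at $z\in E'$ from the same relation at $z+(v,s)$, for $(v,s)\in N(z)$. By \eqref{E:taylor},
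\[
\Big|\sum_i\big(sp_i'(t)\cdot\Xi_i(\pi_iz)+p_i(t)\cdot A_i(\pi_iz)(v+s\gamma_i'(t)e_i)\big)\Big|\lesssim\kappa a\rho.
\]
This is a linear form in $(v,s)$, and $N(z)$ is a substantial part of $[-\rho,\rho]^{d+1}$. So its coefficients are $\lesssim\kappa a$. This proves \eqref{E:prolong}, and in particular $\Xi'$ is a solution.

Suppose finally that $\Xi$ is split. By Fubini we may shrink $E'$ so that all the sets $N_0(z)$ contain the same vectors $v_1,\ldots,v_d$, with determinant $\gtrsim\rho^d$. Write $e_l=\sum_q\alpha_{lq}v_q$ with $|\alpha_{lq}|\lesssim1/\rho$. On $\pi_dE'$, the function $\Xi_{d,l}$ differs negligibly from $a^{-1}\sum_q\alpha_{lq}\partial_{v_q}\Xi_d$. Applying the same operator to \eqref{E:A} shows that $\Xi'$ is split.
\end{proof}

What remains is an elimination argument, in the spirit of Abel's method for functional equations.

\begin{proof}[Proof of Proposition~\ref{P:nosol}]
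Suppose that a non-trivial admissible solution exists. We may take $m=1$. Apply Lemma~\ref{L:diff} a large fixed number $k$ of times. We obtain a non-trivial solution with scalar components $\xi_{i,w}$, indexed by the words $w\in\{0,\ldots,d\}^k$. We may assume that each $\xi_{i,w}(\pi_iz)$ is either negligible on $E$ or substantial on $E$. The index $d$ plays no special role from now on, so we relabel to have $c_1>\ldots>c_d>c_0:=0$.

Write a relation as a tuple $(\psi_1,\ldots,\psi_d)$, where $\psi_i$ is a formal combination of symbols $t^bw$, standing for $t^b\xi_{i,w}(\pi_iz)$. We start from $\psi_i=c_it^{c_i}\emptyset$. By \eqref{E:prolong}, each application of the lemma allows one operation. We may append a letter $l$ to all the words, which we denote by $[l]$. We may apply the operation $\partial$, which acts on $\psi_i$ by $t^bw\mapsto bt^bw0+c_it^{b+c_i}wi$. We may also use a combination of these, such as $V_{l,\beta}=\partial-c_lt^{c_l}[l]-\beta[0]$. On $\psi_i$,
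\[
V_{l,\beta}(t^bw)=(b-\beta)t^b\,w0+c_it^{b+c_i}\,wi-c_lt^{b+c_l}\,wl.
\]
Only finitely many relations arise below, and we include them all when applying the lemma. For $l\geq1$, the operation $V_{l,\beta}$ removes the exponent $\beta$ from $\psi_l$ and creates no new exponent there. It at most triples the number of exponents in the other components. So, for any $j\ge1$, a sequence of at most $n_0=n_0(d)$ such operations with $l\ne j$ annihilates all the components except $\psi_j$. We take $n_0\ge d$ and $k=(d+1)n_0$.

Compare words by their number of $1$'s, then by their number of $2$'s, and so on up to $d$. Let $w$ be maximal among the words for which some $\xi_{i,w}$ is substantial. Some letter $j$ occurs at least $n_0$ times in $w$.

Suppose that $j\ge1$. Read $w$ from left to right. Perform the $n\le n_0$ eliminating operations at occurrences of $j$, and append the letter of $w$ at all the other positions. The resulting relation involves only $\psi_j$. Its coefficient of $t^{(n+1)c_j}$ is $c_j^{n+1}\xi_{j,w}$ plus a combination of terms $\xi_{j,w'}$. Here $w'$ arises from $w$ by changing $n$ letters $j$ into letters $l_1,\ldots,l_n$, not all equal to $j$, with $\sum c_{l_q}=nc_j$. Some $c_{l_q}$ then exceeds $c_j$, so $w'$ is greater than $w$ and $\xi_{j,w'}$ is negligible. As $t$ is independent of $\pi_jz$ and $E$ is substantial, \eqref{E:remez} shows that $\xi_{j,w}$ is negligible.

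Suppose that $j=0$. Apply $\partial-c_l[0]$, for $2\le l\le d$, at occurrences of $0$, and append the letter of $w$ elsewhere. Up to greater words, the result is $c_1\prod_{l\ge2}(c_1-c_l)t^{c_1}\xi_{1,w}$. So $\xi_{1,w}$ is negligible.

In both cases the relation $\sum_ic_it^{c_i}\xi_{i,w}$ loses a term. By $(\mathrm S_{d-1})$ all the $\xi_{i,w}$ are negligible, against the choice of $w$.
\end{proof}

\subsection{From correlation to solutions}

\begin{proposition}\label{P:produce}
If $(\mathrm U_d)$ fails, there is a non-trivial split solution. If $(\mathrm U_d)$ holds and $(\mathrm T_d)$ fails, there is a non-trivial solution.
\end{proposition}

\begin{proof}
We call these case U and case T. Replace every $F_i$ by its de la Vall\'ee Poussin mean of order $\lambda$ in $x_i$, and telescope over dyadic $\lambda\geq M/4r$. This reduces Theorem~\ref{T:smooth} to the bound $C\exp(-(\log\lambda r)^c)$ when each $F_i$ has spectrum in $|\xi_i|\le4\lambda$ and some $F_j$ has spectrum in $|\xi_j|\ge\lambda$. So we may assume that $\Lambda$ is substantial for such functions, with $L=\log(\lambda r)$.

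From now on, let $M\asymp\exp(L^c)$ with $c$ small, chosen so that $\ell=M/\lambda$ is a scale. Then $\ell/r$ and $\lambda\ell^2$ are negligible.

\smallskip
\noindent\textbf{Step 1: local $U^2$ control.} We claim that if $\Lambda$ is substantial for bounded functions $F_l$ that are $\lambda$-regular in the respective directions $e_l$, then $[F_i]_{\nu,\nu}$ is substantial for each $i$, where $\nu=\nu_{\ell,i}$.

In case T put $z_u=(x,t+u)$ and $w_l(t)=\gamma_l'(t)e_l$. In case U choose $k\ne i$ and put
\[
z_u=\big(x-ue_k,\gamma_k^{-1}(\gamma_k(t)+u)\big),\qquad w_l(t)=\frac{\gamma_l'(t)}{\gamma_k'(t)}e_l-e_k.
\]
In both cases $\pi_lz_u=\pi_lz+uw_l(t)+O(u^2)e_l$, and in case U we have $\pi_kz_u=\pi_kz$. Substitute $z_u$ for $z$ and average over $u\in[0,\ell]$. The weight and the measure change negligibly. By Cauchy--Schwarz,
\[
\E_{u,u'}\int_Z\prod_lF_l(\pi_lz+uw_l(t))\overline{F_l}(\pi_lz+u'w_l(t))\,dz
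\]
is substantial, where $l=k$ is omitted in case U.

Take a smooth partition of unity in $t$ at scale $M^{-2}$, and freeze the vectors $w_l(t)$ on each piece. This costs $\lesssim\lambda\ell M^{-2}=1/M$. On each piece, use \eqref{E:replace} to convolve the $i$-th factor with $\nu$. This is allowed by $(\mathrm U_d)$ in case T and by $(\mathrm T_{d-1})$ in case U. The ratio of the scales is at most $e^{-L/2}$, so the total cost is negligible if $c$ is small. It follows that $\E_{t,u,u'}[\Delta_{(u-u')w_i(t)}F_i]_\nu$ is substantial.

Discard the event $|u-u'|\le\delta\ell$, for a small substantial $\delta$. The remaining law of $(u-u')w_i(t)$ is $\lesssim\nu$ in case T. It is $\lesssim\nu*\nu_{\ell,k}$ in case U, because $\gamma_i'/\gamma_k'$ has non-vanishing derivative. The claim follows from non-negativity and monotonicity.

\smallskip
\noindent\textbf{Step 2: characters.} For $i=1,\ldots,d$ in turn, write $\Lambda=\int F_i\cD$. Let $P$ be a smooth, real, even multiplier $\psi(\xi_i/\lambda)$ that fixes $F_i$. We take it supported in $|\xi_i|\le8\lambda$, and also in $|\xi_i|\ge\lambda/2$ if $i=j$. Then $\|P\cD\|_2^2$ is substantial, and it is the value of $\Lambda$ with $P^2\overline\cD$ in place of $F_i$. By Step 1 and Lemma~\ref{L:local}, $\int\cD\,P^2\chi$ is substantial for some $(\ell,i)$-character $\chi$, with frequency $\xi$ say. Up to $O(1/M)$ in $L^1$, the function $P^2\chi$ equals the character $\psi(\xi/\lambda)^2\chi$, which is $\lambda$-regular in the direction $e_i$. We replace $F_i$ by this character.

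So we may assume that each $F_i$ is an $(\ell,i)$-character with frequency function $|\xi_i|\le8\lambda$, and that $|\xi_j|\ge\lambda/2$ on the support of $F_j$.

\smallskip
\noindent\textbf{Step 3: the equation.} Put $\Phi=\prod_iF_i\circ\pi_i$ and take a scale $\ell'\asymp\ell M^{-1/2}$. For $z$ in a substantial set $E$, the mean of $\Phi$ on the dyadic $t$-interval of length $\ell'$ through $z$ is substantial. Outside a negligible set of $z$, on this interval $\Phi$ is, up to a negligible error, a multiple of a linear phase with frequency $\sum_i\gamma_i'(t)\xi_i(\pi_iz)$. This frequency is therefore $\lesssim1/\ell'$. So $\Xi_i=\xi_i/8\lambda$ is a non-trivial solution with error $\lesssim M^{-1/2}$. This settles case T.

\smallskip
\noindent\textbf{Step 4: splitting.} In case U, the function $\Phi$ has substantial mean on a substantial set of dyadic $\ell'\times\ell'$ squares parallel to the $(x_d,t)$-plane. In each such square, a substantial set of rows and a substantial set of columns have substantial mean. Taking their intersections, we may assume that, for $z\in E$, the mean of $\Phi$ on the $x_d$-interval through $z$ is also substantial.

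For $i<d$ let $g_i(p,u)$, $u\in[0,1)$, be the rescaled restriction of $F_i$ to the $(\ell',d)$-segment through $p$, and let $g_0=1$. Outside a negligible set, $F_d\circ\pi_d$ is a multiple of a linear phase on the $x_d$-interval. Expand this phase in a Fourier series. We find integers $k(z)$ with $|k(z)-\ell'\xi_d(\pi_dz)|\lesssim1$, and numbers $|b(z)|\le1$, for which
\[
\mathcal L=\int_Eb(z)\int_\T e(k(z)u)\,G_z(u)\,du\,dz,\qquad G_z(u)=g_0(x,u)\prod_{i<d}g_i(\pi_iz,u),
\]
is substantial.

Consider $\mathcal L$ as a form in arbitrary bounded $g_1,\ldots,g_{d-1}$. If it is substantial, then so is $\int_Z\|G_z\|_{U^2(\T)}^4dz$. Expand the norm and apply $(\mathrm T_{d-1})$ for each fixed parallelogram in $u$. The second multiplicative derivatives of $g_i$ in $u$ then have, on average, substantial mass at moderate frequencies in $x_i$. So, for a substantial $\rho$,
\[
\E_{v\sim\nu_{\rho,i}}\int\big\|g_i(p+v,\cdot)\overline{g_i(p,\cdot)}\big\|^4_{U^2(\T)}dp
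\]
is substantial. By non-negativity we may take $v$ uniform on $\T e_i$, and then fix the $i$-th coordinate of $p+v$. Hence $g_i$ has substantial correlation with a bounded function $a_i(p)g_i^0(p,u)e(k_i(p)u)$, where $k_i(p)\in\Z$ and $g_i^0$ does not depend on $p_i$.

Apply this to the dual function of each slot in turn, as in Step 2. We may then assume that every $g_i$ has this form. Since $g_i^0(\pi_iz,u)=g_i^0(x,u)$, the integral
\[
\int_\T e\Big(\Big(k(z)+\sum_{i<d}k_i(\pi_iz)\Big)u\Big)\prod_{i<d}g_i^0(x,u)\,du
\]
is substantial on a substantial part of $E$. By Bessel's inequality, for each $x$ this allows only moderately many frequencies. So $k(z)+\sum_{i<d}k_i(\pi_iz)=k_0(x)$ on a substantial part of $E$, for some function $k_0$. Dividing by $8\lambda\ell'$ gives \eqref{E:A}.
\end{proof}

\section{From integrals to sums}\label{se:4}

In this section $N$ is real, $L=\log N$, and we use Theorem~\ref{T:smooth}. With $t$ ranging over $I\cap N^{-1}\Z$, put
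\[
\Lambda_N(F_0,\ldots,F_d)=\E_t\int_{\T^d}F_0(x)\prod_{i=1}^dF_i(x+t^{c_i}e_i)\,dx,\qquad m_N(\xi)=\E_t\,e\Big(\sum_i\xi_it^{c_i}\Big).
\]
An integer $k$ is \emph{$i$-major} if $|k-aN^{c_i}/q|\lesssim1$ for some moderate integers $a$ and $q\geq 1$, with $a=0$ when $c_i\notin\N$. In any family with uniform bounds there are moderately many such $k$. A function $F_i$ is \emph{structured} if $\int F_i(x)e(-kx_i)\,dx_i$ has substantial $L^2$ norm for some $i$-major $k$.

Let $\cC_i(\lambda)$ be the class of moderate functions $e(\theta x_i)G$ with the following two properties. The \emph{twist} $\theta$ is an integer valued function that does not depend on $x_i$ and satisfies $|\theta|\lesssim N^{c_i}$. The function $G$ is $\lambda$-regular in the direction $e_i$. These classes are closed under translations, conjugation and products. Consider the statement

\begin{itemize}
\item[] $\mathrm H(\lambda_1,\ldots,\lambda_d)$: if $F_0$ is moderate, $F_i\in\cC_i(\lambda_i)$ and $\Lambda_N(F_0,\ldots,F_d)$ is substantial, then $F_1,\ldots,F_d$ are structured.
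\end{itemize}

\begin{proposition}\label{P:inverse}
$\mathrm H(N^{c_1},\ldots,N^{c_d})$ holds.
\end{proposition}

Replacing $G$ by its Fej\'er mean of order $K\lambda$ in $x_i$ costs $\lesssim K^{-1/2}$ in $L^1$, and does not increase any Fourier coefficient. So in proving $\mathrm H$ we may assume that the $F_i$ are \emph{band-limited}, meaning that $G$ has degree $\lesssim\lambda_i$ in $x_i$.

\subsection{Low frequencies}

\begin{lemma}\label{L:base}
There is a fixed $\epsilon>0$ such that $\mathrm H(N^\epsilon,\ldots,N^\epsilon)$ holds.
\end{lemma}

\begin{proof}
Let $\epsilon_0=1/(10d)$. We first show that, for $|\xi_i|\lesssim N^{c_i}$, we have $|m_N(\xi)|\le N^{-\epsilon_1}$ with a fixed $\epsilon_1>0$, unless for every $i$
\begin{equation}\label{E:arcs}
|\xi_i-a_iN^{c_i}/q_i|\le N^{\epsilon_0},\qquad q_i\le N^{\epsilon_0},
\end{equation}
where $a_i/q_i$ is a reduced fraction, equal to $0/1$ if $c_i\notin\N$.

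Let $\phi(t)=\sum_{c_i\notin\N}\xi_it^{c_i}$ and let $A$ be the largest absolute value of its coefficients. If $A\le N^{\epsilon'}$ with $\epsilon'$ small, the assertion follows from partial summation and (Weyl). Otherwise, apply van der Corput differencing $D>\max c_i$ times, with shifts of size at most $N^{1-\eta}$. This removes the polynomial part. Let $s$ be as in (vdC). Discard the shifts smaller than $N^{1-2\eta}$. By \eqref{E:remez}, we can also discard the $t$ with $|\phi^{(D+s)}(t)|\le AN^{-\eta/2}$. On the $O(1)$ remaining intervals, the $s$-th derivative of the phase in $n=Nt$ has size $AN^{-s+O(\eta)}$, and (vdC) applies.

Take $\epsilon=\min(\epsilon_0,\epsilon_1)/2d$ and band-limited $F_i\in\cC_i(N^\epsilon)$. For fixed $x$, expanding each $F_i$ on its line gives $\lesssim N^{d\epsilon}$ terms. So, at negligible cost, we may set $F_i=0$ on the lines where its spectrum misses \eqref{E:arcs}. On each other line, choose such a fraction $a_i/q_i$ and let $k_i$ be the integer nearest to $a_iN^{c_i}/q_i$. Then $G_i=e(-k_ix_i)F_i$ has degree $O(N^{\epsilon_0})$ in $x_i$.

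Split $n$ into residue classes modulo $q=\prod q_i$ and compare the sums with integrals. Up to a negligible error, $\Lambda_N=\Lambda(\mathfrak SW;G_1,\ldots,G_d)$. Here $W$ and $\partial_tW$ are moderate, and
\[
\mathfrak S(x)=\E_{n\bmod q}\,e\Big(\sum_{c_i\in\N}a_in^{c_i}/q_i\Big)\ll(\max_iq_i)^{-c}
\]
by (Weyl). We may thus restrict to moderate $q_i$. The $a_i$ are then moderate too, and by pigeonholing we may take all of them constant. By Theorem~\ref{T:smooth}, each $G_i$ has substantial mass at moderate frequencies in $x_i$. So $F_i$ is structured.
\end{proof}

\subsection{Local uniformity}
Put $\eta=\epsilon/(2\max_i\lceil c_i\rceil+2)$. For the rest of the section, $1\le\lambda_i\le N^{c_i}$ and the largest $\lambda_i$ exceeds $N^\epsilon$. We relabel so that the largest is $\lambda=\lambda_1$. Take a scale $\ell\asymp N^\eta/\lambda$ and put $\nu=\nu_{\ell,1}$.

Let $\mu_\tau$ be a random measure of the kind allowed in box norms. We call it \emph{spreading} if there is a fixed power of two $m$ with the following property. For every substantial $\delta$, with probability at least $1-\delta$ in independent $\tau_1,\ldots,\tau_m$, the set
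\[
\Big\{\xi_1:\ |\xi|\le\lambda/\delta,\ \prod_l\widehat\mu_{\tau_l}(\xi)\ge\delta\Big\}
\]
is covered by moderately many intervals of length $1/\ell$. The next argument follows \cite{KKL}.

\begin{lemma}[Concatenation]\label{L:concat}
Let $\mu_{1,\tau},\ldots,\mu_{s,\tau}$ be spreading, and let $f$ be moderate and $\lambda$-regular in all directions. If $n\ge1$ is fixed and $\E_\tau[f]_{\mu_{1,\tau},\ldots,\mu_{s,\tau},\nu^{\times n}}$ is substantial, then so is $[f]_{\nu^{\times n'}}$, for some fixed $n'\ge n$ independent of $f$.
\end{lemma}

\begin{proof}
Let $\mathcal K_\tau$ be a list of measures. We first show that if $\E_\tau[f]_{\mathcal K_\tau,\mu_\tau}$ is substantial, then so is
\begin{equation}\label{E:merge}
\E_{\tau,\tau'}[f]_{\mathcal K_\tau,\mathcal K_{\tau'},\mu_\tau*\mu_{\tau'}}.
\end{equation}
Denote by $v_j$ the variables of $\mathcal K_\tau$ and by $h$ that of $\mu_\tau$. Use Cauchy--Schwarz in $x$ to remove the factor $f(x)$, which duplicates $\tau$, $v$ and $h$. Up to conjugation, the factors that involve no $v_j$ or $v_j'$ form $g(x)=f(x+h)\overline f(x+h')$. After the shift $x\mapsto x-\sum v_j-\sum v_j'$, every other factor is independent of some $v_j$ or $v_j'$. Cauchy--Schwarz in each of these variables, followed by monotonicity, shows that $\E[g]_{\mathcal K_\tau,\mathcal K_{\tau'}}$ is substantial. This is \eqref{E:merge}.

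We now induct on $s$, the case $s=0$ being trivial. Iterating \eqref{E:merge}, we reach a substantial average of box norms. Its measures are the $\mu_{j,\tau_l}$ with $j<s$ and $l\le m$, some copies of $\nu$, and $\mu=\mu_{s,\tau_1}*\cdots*\mu_{s,\tau_m}$. With probability at least $1-\delta$,
\[
\widehat\mu(\xi)\le\delta+1_{|\xi|>\lambda/\delta}+C\sum_k\widehat\nu(\xi-ke_1),
\]
where the sum has moderately many terms. The first two terms contribute $\lesssim\delta$, by regularity. If $\mathcal K$ lists the other measures, the term $k$ contributes $\int e(-kv_1)[\Delta_vf]_{\mathcal K}\,d\nu(v)\le[f]_{\mathcal K,\nu}$. So we may replace $\mu$ by $\nu$. Finally, for $l=1,\ldots,m$ in turn, fix the other $\tau$'s and the derivatives along their measures, and apply the induction hypothesis in $\tau_l$.
\end{proof}

\begin{lemma}\label{L:pet}
If $F_i\in\cC_i(\lambda_i)$ are band-limited, $F_0$ is moderate and $\Lambda_N$ is substantial, then $[F_1]_{\nu^{\times s}}$ is substantial for some fixed $s\ge2$.
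\end{lemma}

\begin{proof}
\textbf{Step 1: reduction to polynomials.} Write $F_i=e(\theta_ix_i)G_i$ and $W(x,t)=F_0(x)\prod_ie(\theta_i(x)(x_i+t^{c_i}))$. Take a scale $\ell_0=\delta/\lambda$ with $\delta$ small and substantial. For $y\in[0,\ell_0)^d$, let $\tilde x$ be the point in the $\ell_0$-cube of $x$ that is congruent to $y$ modulo $\ell_0$. Replace $x$ by $\tilde x$ in $W$, and in all the coordinates of $G_i$ other than the $i$-th. By Bernstein's inequality, this changes $\Lambda_N$ by $\lesssim\delta$ after averaging in $y$. The average of $[G_1]_{\nu^{\times s}}$ is unchanged, and equals $[F_1]_{\nu^{\times s}}$. So we may assume that $G_1$ is $\lambda$-regular in all directions.

Put $k=\lceil c_1\rceil$ and $H=[N\ell^{1/k}]\gg N^{\eta/k}$. Replace $t$ by $t+n/N$ and average over $1\le n\le H$. Inside $G_i$, replace $\gamma_i(t+n/N)e_i$ by its Taylor polynomial $P_i(n)$ of order $k$. The cost is $\lesssim\lambda\ell^{1+1/k}$, which is negligible by the choice of $\eta$. Similarly, replace the phase of $W$ by a polynomial in $n$ of large fixed degree, with coefficients depending on $(x,t)$.

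Put $P_0=0$ and $Q_w=P_w-P_1$ for $0\le w\le d$. Then $Q_1=0$, and the other $Q_w$ have degree exactly $k$, because $\gamma_1^{(k)}\ne0$. After a shift of $x$, the $w$-th function is evaluated at $x+Q_w(n)$.

\smallskip
\noindent\textbf{Step 2: PET induction.} Suppose that we have functions evaluated at $x+q(n)$, for a family of polynomials $q$. A \emph{step with base $q_0$} consists of shifting $x$ by $-q_0(n)$, applying Cauchy--Schwarz in $x$ and van der Corput's inequality in $n$, and shifting back by $q_0(n+h)$. Here $h$ is the difference of two uniform variables in $\{1,\ldots,H'\}$, where $H'/H$ is substantial and sufficiently small. The step replaces each $q$ by the two copies
\[
q(n+h)\qquad\text{and}\qquad q(n)+q_0(n+h)-q_0(n).
\]
It lowers the degree of a polynomial phase attached to the base, and it deletes the base if there is no such phase. We merge polynomials whose difference is independent of $n$, multiplying their functions. By induction, every polynomial has the form
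\begin{equation}\label{E:coeff}
q(n)=\sum_\alpha\frac{\mathbf h^\alpha}{\alpha!}Q_{w(\alpha)}^{(|\alpha|)}(n),
\end{equation}
where $\mathbf h$ lists the shifts so far and the indices $w(\alpha)$ depend on $q$.

We follow the function $f$ attached to the zero polynomial, which is $G_1$ at the start. It is unchanged by a step with a non-linear base. A step with a linear base of slope $b$ replaces it by $\overline{\Delta_{hb}f}$.

First use $Q_0$ and its shifts as the base, until the phase and this base have disappeared. When a non-linear base $q_0$ is deleted, choose $q_1\ne q_0$ with $\deg(q_1-q_0)$ minimal. If this degree equals $\deg q_0$, choose $q_1$ of degree $\deg q_0$ if possible, and $q_1=0$ otherwise. The next base is the second copy of $q_1$. With this rule the base always has maximal degree in the family. Count, in each degree, the distinct leading coefficients of the differences between the polynomials and the base. This count is unchanged above $\deg(q_1-q_0)$ and drops by one in that degree. So, as usual, the family becomes linear after $O(1)$ steps. We then delete its non-zero members one at a time.

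There are $O(1)$ possible courses of this process, and we fix one that occurs for a substantial set of relevant $t$. One more use of Cauchy--Schwarz shows that
\[
\E_\tau[G_1]_{\mu_{1,\tau},\ldots,\mu_{s,\tau},\nu,\nu}
\]
is substantial. Here $\tau=(t,\mathbf h)$ consists of $t$ and the shifts from the non-linear steps, and $\mu_{j,\tau}$ is the law of $hb_j(\tau)$, where $b_j$ is the slope of a linear base. By non-negativity, $t$ may again range over all of $I\cap N^{-1}\Z$. If \eqref{E:coeff} has degree $1$, then $w(\alpha)=1$ for $|\alpha|<k-1$. So each slope has the form
\[
b(\tau)=N^{-k}\sum_{|\alpha|=k-1}\frac{\mathbf h^\alpha}{\alpha!}\big(\gamma_{w(\alpha)}^{(k)}(t)e_{w(\alpha)}-\gamma_1^{(k)}(t)e_1\big),
\]
where $\gamma_0=0$ and some $w(\alpha)$ differs from $1$.

\smallskip
\noindent\textbf{Step 3: spreading.} By Lemma~\ref{L:concat}, it remains to show that the law $\mu_\tau$ of $hb(\tau)$ is spreading. We keep only the coordinates of $\xi$ on which $\xi\cdot b$ depends, and these include $\xi_1$. Let $p(\xi)=\E_\tau\widehat\mu_\tau(\xi)$. Suppose that $|\xi|\le\lambda/\delta$ and $p(\xi)\ge1/K$, with $2\le K\le N^c$.

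Apply (Weyl) in the variables that define $h$ and $\mathbf h$, and note that $|\xi|\lesssim N^k$. After pigeonholing, there is a proportion $\gtrsim K^{-C}$ of $t$ for which
\[
|\xi_w\gamma_w^{(k)}(t)-\xi_1\gamma_1^{(k)}(t)-\beta_w|\lesssim K^C/\ell
\]
for all the indices $w=w(\alpha)\neq1$. Here $\beta_wN^{-k}$ is a rational number of height $\lesssim K^C$ that does not depend on $t$. By \eqref{E:remez}, each coordinate of $\xi$ is at distance $\lesssim K^C/\ell$ from $0$ or from some $\pm\beta_w/k!$. So these $\xi$ lie in $\lesssim K^C$ cubes of side $1/\ell$.

Summing dyadically over $K$, we get $\sum_\xi p(\xi)^m\lesssim1$ for a large fixed $m$, where $\xi$ runs over a net of mesh $c\delta/\ell$ in $|\xi|\le\lambda/\delta$. By Markov's inequality, with probability at least $1-\delta$ only moderately many points of the net have $\prod_l\widehat\mu_{\tau_l}\ge\delta/2$. Since $|hb|\ll\ell$, this product is $O(\ell)$-Lipschitz. Hence $\mu_\tau$ is spreading.
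\end{proof}

\subsection{Lowering the top frequency}

\begin{lemma}\label{L:step}
$\mathrm H(\lambda_1N^{-\eta},\lambda_2,\ldots,\lambda_d)$ implies $\mathrm H(\lambda_1,\ldots,\lambda_d)$.
\end{lemma}

\begin{proof}
Note that $\cC_1(\lambda_1N^{-\eta})=\cC_1(1/\ell)$. A \emph{dual function} is defined by $\int F\cD=\Lambda_N(F_0,F,F_2,\ldots,F_d)$, with $F_0$ moderate and $F_i\in\cC_i(\lambda_i)$. It has the form $\E_tD_t$, where $D_t$ is a product of translates of these functions. For each $v$, $\E_t\Delta_{ve_1}D_t$ is again a dual function.

\begin{claim*}
Let $S$ be a substantial union of $(\ell,1)$-segments. Let $|\xi|\lesssim N^{c_1}$ be constant on each of them, and suppose that $\cD e(\xi x_1)$ has substantial mean on each of them. Then $F_2,\ldots,F_d$ are structured, and $|\xi-k|\lesssim1/\ell$ on a substantial part of $S$, for some $1$-major $k$.
\end{claim*}

Choose unimodular constants $a$ on the segments so that $\chi=1_Sa\,e(\xi x_1)$ makes the means of $\cD\chi$ positive. Let $v$ be Gaussian with standard deviation $\delta\ell$, where $\delta$ is small and substantial. By Cauchy--Schwarz,
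\[
\E_v\Lambda_N(\Delta_{ve_1}F_0,\Delta_{ve_1}\chi,\Delta_{ve_1}F_2,\ldots,\Delta_{ve_1}F_d)\ge\Big|\int\cD\chi\Big|^2.
\]
Up to $O(|v|/\ell)$ in $L^1$, we have $\Delta_{ve_1}\chi=1_Se(v\xi)\in\cC_1(1/\ell)$. By the hypothesis, this function is structured for a substantial set of $v$, and we may take the same frequency for all of them. Square the corresponding Fourier coefficient and integrate over $v$. We find that
\[
\E_{x,x'}1_S(x)1_S(x')\exp\big(-2\pi^2\delta^2\ell^2(\xi(x)-\xi(x'))^2\big)
\]
is substantial, where $x$ and $x'$ range over pairs on a common line parallel to $e_1$. So $|\xi-\theta|\lesssim1/\ell$ on a substantial union of segments $S'\subseteq S$, for some twist $\theta$. Now $\chi1_{S'}\in\cC_1(1/\ell)$, and $\int\cD\chi1_{S'}$ is substantial. A second use of the hypothesis shows that $\chi1_{S'},F_2,\ldots,F_d$ are structured. This proves the claim.

\smallskip
Now let $\Lambda_N(F_0,\ldots,F_d)=\int F_1\cD$ be substantial, with band-limited $F_i\in\cC_i(\lambda_i)$. Let $\theta$ be the twist of $F_1$. Put
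\[
\cD'(x)=\E_y\,e(\theta(x)y)\cD(x+ye_1),
\]
where $y$ is distributed according to the Fej\'er kernel of order $K\lambda$, with $K$ large and moderate. Then $\cD'=\E_y\E_tD_{y,t}$ is an average of dual functions, built from translates of $F_2,\ldots,F_d$. Moreover, $\overline{\cD'}\in\cC_1(\lambda)$ is band-limited, and $\int\overline{\cD'}\cD\ge\|\cD'\|_2^2$ is substantial. By Lemmas~\ref{L:pet} and~\ref{L:local}, $\|\cD'\|_{U^s(J)}$ is substantial for a substantial set of $(\ell,1)$-segments $J$.

We show that $s$ can be lowered if $r=s-2\ge1$. Regard $D=\cD'1_J$ as a function on $\R$. By the $U^2$ inverse theorem, for $h$ in a substantial subset $\mathcal H_J$ of $[-\ell,\ell]^r$ there is $\xi_J(h)$ such that
\begin{equation}\label{E:U2}
\ell^{-1}\int\Delta_{h_1}\cdots\Delta_{h_r}D(u)\,e(\xi_J(h)u)\,du
\end{equation}
is substantial. By Bernstein's inequality $|\xi_J(h)|\lesssim N^{c_1}$. Expand the factor $D(u+h_1+\cdots+h_r)$ as an average over $(y,t)$. Each of the other factors of $D$ is independent of some $h_l$, so we can remove them by Cauchy--Schwarz in $h_1,\ldots,h_r$. This is the dual--difference interchange of \cite{PP}. It shows that
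\[
\ell^{-1}\int\E_y\E_t\Delta_{h_1^0-h_1^1}\cdots\Delta_{h_r^0-h_r^1}(D_{y,t}1_J)(u)\,e(\xi^*u)\,du,\qquad\xi^*=\sum_{\omega\in\{0,1\}^r}(-1)^{|\omega|}\xi_J(h^\omega),
\]
is substantial for a substantial set of $(J,h^0,h^1)$ with all the points $h^\omega=(h_l^{\omega_l})_l$ in $\mathcal H_J$.

The derivative of $1_J$ is the indicator of a subinterval. We remove it by a Fourier expansion on $J$, which changes $\xi^*$ by $\lesssim1/\ell$. For each $(h^0,h^1)$, fix a suitable $y$ and apply the claim. After pigeonholing, $|\xi^*-k|\lesssim1/\ell$ for a single $k$ and a substantial set of $(J,h^0,h^1)$. Fix $h^1$, and pigeonhole $\xi^*-k$ into an interval of length $\delta/\ell$ with $\delta$ small and substantial. We may then assume in \eqref{E:U2} that $\xi_J(h)=\sum_{l\le r}\xi_{J,l}(h)$, where $\xi_{J,l}$ does not depend on $h_l$. Square \eqref{E:U2} and integrate over all $h$. Cauchy--Schwarz in each $h_l$ removes the phases, and shows that $\|\cD'\|_{U^{s-1}(J)}$ is substantial for a substantial set of $J$.

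So we may take $s=2$. The $U^2$ inverse theorem and the claim, for a suitable $y$, now show that $F_2,\ldots,F_d$ are structured.

It remains to treat $F_1$. The conclusion just reached holds for every tuple in our classes. For $i=2,\ldots,d$ in turn, apply it with $F_i$ replaced by the conjugate of the twisted Fej\'er mean of the dual function of the $i$-th slot. This lets us replace $F_i$ by $g_i\,e(k_ix_i)$, where $k_i$ is $i$-major and $g_i$ is moderate and independent of $x_i$. Absorb the factors $g_i(x)e(k_ix_i)$ into $F_0$. By Plancherel, $F_1$ has substantial mass on a set of frequencies $|\xi_1|\lesssim N^{c_1}$ on which $m_N(\xi_1,k_2,\ldots,k_d)$ is substantial. Lemma~\ref{L:base}, applied to pure exponentials, shows that these frequencies are $1$-major. So $F_1$ is structured.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:inverse}]
Start from $(N^{c_1},\ldots,N^{c_d})$, and divide the largest entry by $N^\eta$ as long as it exceeds $N^\epsilon$. This ends after a fixed number of steps. Now apply Lemma~\ref{L:base}, and then Lemma~\ref{L:step} backwards along these steps.
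\end{proof}

\section{Proof of main results}\label{se:5}

\begin{proof}[Proof of Theorem~\ref{T:smooth}]
This uses only \S\ref{se:2} and \S\ref{se:3}. Assume $(\mathrm T_{d-1})$ and $(\mathrm S_{d-1})$. Split solutions are admissible, so Propositions~\ref{P:nosol} and~\ref{P:produce} give $(\mathrm U_d)$. Now all solutions are admissible, and the same two propositions give $(\mathrm S_d)$ and $(\mathrm T_d)$.
\end{proof}

We need two facts about a single non-integer exponent $b>0$. First, $(n^b)_{n\le N}$ has discrepancy $O(N^{-c})$ modulo $1$, by (vdC) and the Erd\H os--Tur\'an inequality. Second, for bounded $f$ we have, by \cite{BW,BKQW},
\begin{equation}\label{E:single}
\frac1N\sum_{n=1}^NT^{[n^b]}f\to\E(f|\cI(T))\quad\text{a.e.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:rate}]
By dyadic decomposition it suffices to treat averages over $N/4\le n\le N/2$, for real $N$. Suppose that the $L^1$ norm $\delta$ of such an average is substantial, with $L=\log N$. Choose $|f_0|\le1$ whose integral against the average is $\delta$. For $x\in X$, $u\in[0,1)^d$ and $0\le i\le d$, put
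\[
F_{i,x}(u)=f_i\big(T_1^{[N^{c_1}u_1]}\cdots T_d^{[N^{c_d}u_d]}x\big).
\]
Then $F_{i,x}\in\cC_i(N^{c_i})$ for $i\ge1$. Let $\beta=c\delta$, and let $\Omega$ be the set of $u$ with $u_i<1-2^{-c_i}$ and $\{N^{c_i}u_i\}<\beta$ for all $i$. For $u\in\Omega$ we have $[N^{c_i}u_i+n^{c_i}]=[N^{c_i}u_i]+[n^{c_i}]$, unless $\{n^{c_i}\}>1-\beta$. The exceptional $n$ have proportion $O(\beta+N^{-c})$. Since the $T_i$ commute and preserve $\mu$,
\[
\Big|\int_X\Lambda_N(1_\Omega F_{0,x},F_{1,x},\ldots,F_{d,x})\,d\mu(x)\Big|\ge\frac{\delta}{2}|\Omega|\gg\delta^{d+1}.
\]
By Proposition~\ref{P:inverse}, $F_{j,x}$ is structured for some $x$.

On the other hand $f_j=T_jg-g$. So, outside a set of $u_j$ of measure $O(N^{-c_j})$, the function $F_{j,x}$ is the increment of a bounded function under the shift $N^{-c_j}e_j$. Its $k$-th Fourier coefficient in $u_j$ is therefore $O((1+|k|)N^{-c_j})$. As $c_j\notin\N$, every $j$-major $k$ is moderate, and this bound is negligible. This is a contradiction.
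\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Denote \eqref{E:powers} by $A_N$. Suppose first that $c_j\notin\N$ and $f_j=T_jg-g$ with $g$ bounded. For each $\varrho>1$, Theorem~\ref{T:rate} gives $\sum_k\|A_{[\varrho^k]}\|_1<\infty$. So $A_{[\varrho^k]}\to0$ a.e. The functions are bounded, so letting $\varrho\to1$ along a sequence gives $A_N\to0$ a.e.

Suppose next that $c_j\notin\N$ and $\E(f_j|\cI(T_j))=0$. For every bounded $g$, the previous case and \eqref{E:single} give
\[
\limsup_{N\to\infty}|A_N|\le\prod_{i\ne j}\|f_i\|_\infty\cdot\E\big(|f_j-(T_jg-g)|\,\big|\,\cI(T_j)\big)\quad\text{a.e.}
\]
By the mean ergodic theorem, the integral of the right side can be made arbitrarily small. So again $A_N\to0$ a.e.

Hence each $f_j$ with $c_j\notin\N$ may be replaced by $\E(f_j|\cI(T_j))$, which factors out of the average. What remains is an average for commuting transformations along integer monomials of distinct degrees. It converges a.e. by \cite{KMPWW}.
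\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:weights}]
By \eqref{E:single} and the approximation above, which does not involve $w$, we may assume that $f=Tg-g$ with $g$ bounded. We may also fix a rational $\varepsilon$. For $N$ a power of two, put $H=[(\log N)^{1+\varepsilon/2}]$ and
\[
B_N=\E_{N\le n<2N}\big|\E_{1\le h\le H}T^{[(n+h)^c]}f\big|^2.
\]
By the spectral theorem,
\[
\int B_N\,d\mu\ll\frac1H+\sup_{|\alpha|\le1/2,\ h\ne h'}\alpha^2\big|\E_ne\big(\alpha[(n+h)^c]-\alpha[(n+h')^c]\big)\big|.
\]
Let $\eta>0$ be small. We may assume that $|\alpha|\ge N^{-\eta}$. Write $e(\alpha[u])=e(\alpha u)e(-\alpha\{u\})$, and replace the second factor by its Fej\'er mean of order $N^\eta$. By the discrepancy bound this costs a negative power of $N$. The Fourier coefficients have $\ell^1$ norm $O(\log N)$.

We are left with the phases $\phi(n)=(\alpha+k)(n+h)^c-(\alpha+k')(n+h')^c$, where $|k|,|k'|\le N^\eta$. They satisfy $|\phi^{(s)}|\asymp AN^{-s}$ for each fixed $s$. Here $A=|k-k'|N^c$ if $k\ne k'$, and $A=|\alpha+k||h-h'|N^{c-1}$ otherwise. In both cases $A\ge N^{c-1-\eta}$, so (vdC) gives a power saving. Thus $\int B_N\,d\mu\ll1/H$. This is summable over powers of two, so $B_N\to0$ a.e.

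For such $x$ and any $N<N'\le2N$, shifting $n$ by $h$ and averaging gives
\[
\Big|\sum_{N\le n<N'}w(n)T^{[n^c]}f(x)\Big|\ll NB_N(x)^{1/2}+H+H\sum_{n\le3N}|w(n+1)-w(n)|=o(N).
\]
The theorem follows by summing over dyadic blocks.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:noncomm}]
If $c_1<1$, this is \cite[Corollary~1.3]{DKS}. Otherwise put $w(n)=\prod_{i\ge2}T_i^{[n^{c_i}]}f_i(x)$. This sequence changes its value $O(N^{c_2})$ times up to $N$. By the same corollary, its averages converge a.e. to $\prod_{i\ge2}\E(f_i|\cI(T_i))$. Now apply Theorem~\ref{T:weights}.
\end{proof}

\end{document}
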